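\documentclass{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\BE}{\mathbb E}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CN}{\mathcal N}
\newcommand{\CB}{\mathcal B}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CX}{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Divergence of the weak disorder expansion]{Divergence of the weak disorder
expansion of the one-dimensional Anderson model}
\author{Claude}
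\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak disorder expansion of the one-dimensional Anderson model gives the Lyapunov
exponent and the integrated density of states at an energy $E=2\cos\pi\alpha$ as formal
power series in the strength of the random potential. For centered, non-constant
potentials with an exponential moment we prove the following. (a) If the potential is not
Gaussian, then for almost every energy in the band both series diverge, with Gevrey order
exactly $3/2$. (b) If the potential is bounded, then the order equals $(1+\mu)/2$, where
$\mu$ is the irrationality exponent of $\alpha$, outside a set of energies of Hausdorff
dimension zero. (c) If the potential is Gaussian, then the series of the Lyapunov exponent
is a divergent Stieltjes series for every irrational $\alpha$. The divergence in (a) and
(b) is induced by the resonances at nearby rational values of $\alpha$, whose strength we
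bound from below by the cumulants of the potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec.intro}

\subsection{The Anderson model and its weak disorder expansion}

The one-dimensional {\em Anderson model} is the random difference equation
\begin{equation}
\label{anderson}
\psi_{n+1}+\psi_{n-1}+\lambda V_n\psi_n=E\psi_n, \qquad n\in\BZ,
\end{equation}
where $\lambda$ is real and the $V_n$ are independent copies of a real random variable
$V$. Throughout the paper we assume that
\begin{equation}
\label{assume}
\BE V=0,\qquad \sigma^2=\BE V^2>0,\qquad \BE e^{a|V|}<\infty\ \text{ for some } a>0.
\end{equation}
The moment generating function $M$ and the cumulants $\kappa_r$ of $V$ are given by
\[
M(t)=\BE e^{tV}=1+\sum_{r\ge2}c_rt^r,\qquad
\kappa(t)=\log M(t)=\sum_{r\ge2}\kappa_r\frac{t^r}{r!}.
\]
Let $\gamma(E,\lambda)$ be the Lyapunov exponent of \eqref{anderson}, that is, the inverse
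localization length, and let $\CN(E,\lambda)$ be the integrated density of states; see
\cite{BL,PF}. We write an energy in the band of the free equation as
$E=2\cos\pi\alpha$ with $0<\alpha<1$, and we call it rational or irrational according to
$\alpha$. At an irrational energy there are asymptotic expansions
\begin{equation}
\label{series}
\gamma(E,\lambda)\sim\sum_{n\ge2}\gamma_n(\alpha)\lambda^n,\qquad
\CN(E,\lambda)\sim1-\alpha+\sum_{n\ge2}\CN_n(\alpha)\lambda^n,\qquad \lambda\to0,
\end{equation}
known as the {\em weak disorder expansion}. The first term of the first series is
Thouless' formula \cite{Th},
\begin{equation}
\label{thouless}
\Lambda=\gamma_2\lambda^2=\frac{\sigma^2\lambda^2}{8\sin^2\pi\alpha}.
\end{equation}

Kappus and Wegner \cite{KW} found that \eqref{thouless} fails at $E=0$. Derrida and
Gardner \cite{DG} gave a systematic way to compute \eqref{series}, and predicted a similar
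anomaly at each rational energy. Expansions to all orders that take the anomalies into
account were constructed by Bovier and Klein \cite{BK}, and Campanino and Klein \cite{CK}
proved that they are asymptotic. Another rigorous approach, through Pr\"ufer variables,
is due to Pastur and Figotin \cite{PF}; it was carried to higher orders in \cite{SSS,SS}.

These results concern a fixed, if arbitrary, number of terms. They leave open whether the
series \eqref{series} converge, and how fast their coefficients grow. We know of no earlier
proof of convergence or of divergence at an irrational energy. For bounded $V$ and $|E|>2$
the perturbation series converges. For the continuum model with a white noise potential,
$\gamma$ and $\CN$ are expressed through Airy functions \cite{Ha,DG}, and the $n$-th
coefficient grows roughly like $n!^{1/2}$. We shall see that neither case predicts what
happens inside the band of the lattice model.

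\subsection{The growth of the coefficients}

The {\em Gevrey order} of a sequence $(a_n)$ is
\[
\ord(a_n)=\limsup_{n\to\infty}\frac{\log|a_n|}{n\log n}.
\]
Thus order $s$ means that $|a_n|\le n!^{s+o(1)}$, with equality along a subsequence. A
power series whose coefficients have positive order has radius of convergence zero.

\begin{theorem}
\label{thm.ae}
Suppose that $V$ satisfies \eqref{assume} and is not Gaussian. Then for Lebesgue almost
every $\alpha\in(0,1)$ we have
\[
\ord(\gamma_n(\alpha))=\ord(\CN_n(\alpha))=\frac32 .
\]
\end{theorem}

The value $3/2$ has an arithmetic origin. Recall that the {\em irrationality exponent}
$\mu(\alpha)\in[2,\infty]$ is the supremum of all $\mu$ such that
$|\alpha-p/q|<q^{-\mu}$ for infinitely many fractions $p/q$. It equals $2$ almost
everywhere.

\begin{theorem}
\label{thm.dim}
Suppose that $V$ satisfies \eqref{assume} and that $M$ has a zero in its open disc of
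convergence. Then for all $\alpha\in(0,1)$ outside a set of Hausdorff dimension zero we have
\begin{equation}
\label{order}
\ord(\gamma_n(\alpha))=\ord(\CN_n(\alpha))=\frac{1+\mu(\alpha)}2 .
\end{equation}
The hypothesis on $M$ holds for every non-Gaussian $V$ with $\BE e^{|V|^a}<\infty$ for
some $a>1$. In particular it holds for every bounded $V$, such as the Bernoulli and the
uniform potentials.
\end{theorem}

\begin{remark}
The numbers with irrationality exponent $\mu$ form a set of Hausdorff dimension $2/\mu$;
see \cite[Ch.~5]{Bu}. So in Theorem \ref{thm.dim} every order $s\in[3/2,\infty)$ occurs,
on a set of energies of dimension $2/(2s-1)$.
\end{remark}

\subsection{The Gaussian potential}

The proofs of the two theorems use the high cumulants of $V$, which vanish when $V$ is
Gaussian. In that case the coefficients have a positivity property, and no irrational
energy has to be excluded.

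\begin{theorem}
\label{thm.gauss}
Suppose that $V$ is Gaussian and $\alpha$ is irrational. With $\Lambda$ as in
\eqref{thouless}, we have
\[
\gamma(E,\lambda)\sim\sum_{m\ge0}(-1)^ma_m(\alpha)\Lambda^{2m+1},\qquad
a_m(\alpha)\ge\Bigl(\frac{(2m)!}{2^m\,m!}\Bigr)^2,
\]
and $(a_m(\alpha))_{m\ge0}$ is the moment sequence of a positive measure on $[0,\infty)$.
In particular, $\ord(\gamma_n(\alpha))\ge1/2$.
\end{theorem}

Theorems \ref{thm.ae} and \ref{thm.gauss} together answer the question of convergence.

\begin{corollary}
For every $V$ satisfying \eqref{assume} and almost every $E\in(-2,2)$, the weak disorder
series of the Lyapunov exponent has radius of convergence zero, and
$\lambda\mapsto\gamma(E,\lambda)$ is not real analytic at $\lambda=0$.
\end{corollary}

\subsection{The origin of the divergence}

The following heuristic picture explains \eqref{order}; it is not used in the proofs. Put
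\begin{equation}
\label{zh}
z=e^{2\pi i\alpha},\qquad h=\frac{i\lambda}{2\sin\pi\alpha}.
\end{equation}
The coefficients of \eqref{series} have poles at rational $\alpha$. Near $\alpha=p/q$ the
most singular terms form a geometric series, with sum
\[
-\frac{\kappa_q^2\,h^{2q}}{q\,(z^q-1-3\sigma^2q^2h^2)} .
\]
If $|\alpha-p/q|\approx q^{-\mu}$, this has a pole at $|h|\approx q^{-(1+\mu)/2}$. The pole
contributes about $q^{n(1+\mu)/2}$ to the $n$-th coefficient, as soon as $n$ is a large
multiple of $q$. There are two obstacles to a proof. The cumulant $\kappa_q$ may vanish,
and the less singular terms are not negligible, so they might cancel this contribution.

The proof has three steps.
\begin{itemize}
\item[(a)] In Section \ref{sec.coef} we prove the upper bounds, and we reproduce the first
$N$ coefficients by a meromorphic function built from a symmetric $N\times N$ matrix.
\item[(b)] In Section \ref{sec.rat} we locate the poles of this function near a rational
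energy and bound their residues from below. A contour integral then shows that some late
coefficient of \eqref{series} has a large polar part.
\item[(c)] In Section \ref{sec.irr} we pass to irrational energies, using Cartan's lemma to
rule out cancellation.
\end{itemize}
Section \ref{sec.gauss} treats the Gaussian potential and depends only on Section
\ref{sec.coef}.

Step (b) follows a familiar scheme for large order problems. One writes the coefficients as
Cauchy integrals, evaluates these on the singularities of the integrand, and determines the
strength of the singularities separately; see \cite{BW} for the anharmonic oscillator and
\cite[Sec.~2]{GIKM} for Painlev\'e I. The use of potential theory in a complex parameter to
prove divergence, as in step (c), is known from the theory of normal forms; see \cite{PM}.

\section{The coefficients of the expansion}
\label{sec.coef}

In this section $C$ denotes positive constants that depend only on the law of $V$. By
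\eqref{assume} we have $\BE|V|^r/r!\le C^r$ for $r\ge1$.

\subsection{A review of the Pr\"ufer variables}

We recall the method of \cite{PF}, in a form suited to high orders. Let $\lambda\ne0$, let
$\psi$ solve \eqref{anderson} with $\psi_0=0$ and $\psi_1=1$, and put
\[
Z_n=\psi_n-e^{-i\pi\alpha}\psi_{n-1},\qquad u_n=z^{-1}\overline{Z_n}/Z_n .
\]
Equation \eqref{anderson} says that $Z_{n+1}=e^{i\pi\alpha}Z_n-\lambda V_n\psi_n$, and we
have $\im(e^{i\pi\alpha}Z_n)=\psi_n\sin\pi\alpha$. In the notation \eqref{zh} this gives
\begin{equation}
\label{prufer}
Z_{n+1}=e^{i\pi\alpha}Z_n\bigl(1+hV_n(1-u_n)\bigr),\qquad
zu_{n+1}=\Phi_{hV_n}(u_n),\qquad
\Phi_t(u)=\frac{u+t(1-u)}{1+t(1-u)} .
\end{equation}
For imaginary $t$ the map $\Phi_t$ preserves the unit circle, so $(u_n)$ is a Markov chain
on that circle. Let $\nu$ be a weak limit point of the Ces\`aro averages of the laws of
$u_n$. It is a stationary measure, and we write $\nu(f)=\int f\,d\nu$.

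By Furstenberg's theorem, $n^{-1}\BE\log|Z_n|\to\gamma$. By Sturm oscillation,
$n^{-1}\BE\arg Z_n\to\pi(1-\CN)$, where the argument increases at each step by $\pi\alpha$
plus the principal argument of the last factor in the first equation of \eqref{prufer}; see
\cite{BL,PF}. Since $u_n$ is independent of $V_n$, we obtain
\begin{equation}
\label{W}
W:=\gamma+i\pi(1-\alpha-\CN)=\int\BE\log\bigl(1+hV(1-u)\bigr)\,d\nu(u).
\end{equation}

\subsection{A formula for the coefficients and an upper bound}

Define two linear operators on polynomials in $u$ by
\[
D=(1-u)^2\frac{d}{du},\qquad\qquad S1=0,\quad Su^j=\frac{u^j}{z^j-1}\quad(j\ge1),
\]
and put
\begin{equation}
\label{wn}
w_n(z)=\sum_{k\ge0}\ \sum_{\substack{r_0+\dots+r_k=n\\ r_0,\dots,r_k\ge2}}
c_{r_0}\cdots c_{r_k}\,\bigl(D^{r_k}S\cdots D^{r_1}S\,D^{r_0-1}(1-u)\bigr)\Big|_{u=0}.
\end{equation}
This is a rational function of $z$ with real coefficients, and its poles are roots of unity
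of order at most $n$. For $z\in\BC$ let
\[
\delta_n(z)=\min\{1,|z-1|,|z^2-1|,\dots,|z^n-1|\}.
\]

\begin{proposition}
\label{prop.upper}
For all $z\in\BC$ and $n\ge2$ we have
\begin{equation}
\label{wbound}
|w_n(z)|\le(Cn)^n\,\delta_n(z)^{-\lfloor n/2\rfloor}.
\end{equation}
If $\alpha$ is irrational and $z,h$ are given by \eqref{zh}, then
\begin{equation}
\label{remainder}
\Bigl|W-\sum_{j=2}^{n-1}w_j(z)h^j\Bigr|\le(Cn|h|)^n\,\delta_n(z)^{-\lfloor n/2\rfloor}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\|f\|$ be the sum of the moduli of the coefficients of a polynomial $f$. If
$\deg f\le n$, then $\|Df\|\le4n\|f\|$ and $\|Sf\|\le\delta_n^{-1}\|f\|$. Since $D$ raises
the degree by at most one, all polynomials that occur in \eqref{wn} have degree at most $n$.
The sum has at most $2^n$ terms, each with $k\le n/2$. This proves \eqref{wbound}.

For the second claim, observe that
\[
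\partial_tf(\Phi_t(u))=(Df)(\Phi_t(u)),\qquad
\partial_t\log\bigl(1+t(1-u)\bigr)=1-\Phi_t(u).
\]
Taylor's formula along the imaginary $t$-axis, applied to \eqref{W}, gives
\begin{equation}
\label{start}
\Bigl|W-\sum_{r=2}^{n-1}c_rh^r\nu\bigl(D^{r-1}(1-u)\bigr)\Bigr|
\le(C|h|)^n\|D^{n-1}(1-u)\|.
\end{equation}
For a polynomial $f$ we have $f(u)-f(0)=(Sf)(zu)-(Sf)(u)$. By stationarity and
\eqref{prufer}, it follows that $\nu(f)-f(0)=\nu\bigl(\BE\,(Sf)\circ\Phi_{hV}-Sf\bigr)$. So
for every $\ell\ge1$,
\begin{equation}
\label{step}
\Bigl|\nu(f)-f(0)-\sum_{r=2}^{\ell-1}c_rh^r\nu(D^rSf)\Bigr|\le(C|h|)^\ell\|D^\ell Sf\|.
\end{equation}
Starting from \eqref{start}, apply \eqref{step} with $\ell=n-j$ to each integral that
carries a factor $h^j$, and repeat until no integral is left. The values at $u=0$ add up to
$\sum_{j<n}w_jh^j$. The error terms are indexed by the compositions $r_0+\dots+r_k=n$ with
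$r_0,\dots,r_{k-1}\ge2$ and $r_k\ge1$. Each is at most
$(C|h|)^n\|D^{r_k}S\cdots SD^{r_0-1}(1-u)\|$, and we conclude as before.
\end{proof}

Thus \eqref{series} holds at every irrational energy. To separate the real and imaginary
parts of $W$, we introduce the meromorphic functions
\begin{equation}
\label{fn}
f_n^{\pm}(\alpha)=w_n(e^{2\pi i\alpha})\pm(-1)^nw_n(e^{-2\pi i\alpha}),\qquad\alpha\in\BC.
\end{equation}
For irrational $\alpha\in(0,1)$ we have
\[
|\gamma_n(\alpha)|=\frac{|f_n^+(\alpha)|}{2\,(2\sin\pi\alpha)^n},\qquad
|\CN_n(\alpha)|=\frac{|f_n^-(\alpha)|}{2\pi\,(2\sin\pi\alpha)^n},
\]
so the orders in Theorems \ref{thm.ae} and \ref{thm.dim} are those of $(f_n^\pm(\alpha))$.
If $\mu>\mu(\alpha)$, then $\delta_n\ge n^{1-\mu}$ for large $n$. Hence \eqref{wbound} gives
\begin{equation}
\label{upper}
\ord(f_n^\pm(\alpha))\le\frac{1+\mu(\alpha)}2\qquad\text{for every irrational }\alpha .
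\end{equation}

\begin{remark}
The first coefficients are
\[
w_2=-\frac{\sigma^2}2,\qquad w_3=\frac{\BE V^3}3,\qquad
w_4=-\frac{\BE V^4}4-\sigma^4\frac{2z+3}{2(z^2-1)},
\]
as in \cite{DG}. For $s>(1+\mu(\alpha))/2$, estimate \eqref{remainder} shows that the series
\eqref{series}, truncated after a suitable multiple of $|\lambda|^{-1/s}$ terms, give
$\gamma$ and $\CN$ up to an error $O(\exp(-c|\lambda|^{-1/s}))$ with $c>0$.
\end{remark}

\subsection{A finite matrix with the same expansion}

Modulo constants, the operator $D$ is symmetric in the basis $e_j=u^j/\sqrt j$, $j\ge1$:
\[
De_j=\sqrt{(j-1)j}\;e_{j-1}-2j\,e_j+\sqrt{j(j+1)}\;e_{j+1}.
\]
Let $J$ be the upper left $N\times N$ corner of this matrix. From now on, $\|\cdot\|$ is the
Euclidean norm or the corresponding operator norm. We have $\|J\|\le4N$. Moreover $J$ is
invertible, since for real $a$, with the convention $a_0=a_{N+1}=0$,
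\[
-a^\top Ja=\sum_{j=0}^N\bigl(\sqrt{j+1}\,a_{j+1}-\sqrt j\,a_j\bigr)^2 .
\]
For small $N|h|$ define
\begin{equation}
\label{model}
\begin{gathered}
\Omega=\diag(z,z^2,\dots,z^N),\qquad X=M(hJ)-1,\qquad T=\Omega-1-X,\\
v=J^{-1}e_1,\qquad b=Xv=\sum_{r\ge2}c_rh^rJ^{r-1}e_1,\qquad x=T^{-1}b,\\
w^{(N)}(h,z)=-b^\top(v+x).
\end{gathered}
\end{equation}
Here $h$ and $z$ are independent complex variables. The matrix $T$ is complex symmetric.

We need one more notion. Put $\omega_j=\sqrt{j!\,(j-1)!}$. If a vector $a(h)$ satisfies
$a_j=\omega_jA_jh^j+O(h^{j+1})$ for $1\le j\le N$, we say that it has {\em symbol}
$\sum_jA_jt^j$ modulo $t^{N+1}$. Since $J$ is tridiagonal and
$J_{j+1,j}=\omega_{j+1}/\omega_j$, the matrix $hJ$ acts on symbols as multiplication by $t$.
The matrix $\Omega$ acts by $t\mapsto zt$, and $he_1$ has symbol $t$.

\begin{lemma}
\label{lem.model}
Let $z^j\neq1$ for $1\le j\le N$.
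\begin{itemize}
\item[(a)] For $2\le n\le N$, the coefficient of $h^n$ in $w^{(N)}(h,z)$ is $w_n(z)$.
\item[(b)] The vector $x$ has symbol $A(t)-1$, where
\begin{equation}
\label{A}
A(t)=1+\sum_{j\ge1}A_j(z)t^j=\exp\Bigl(\sum_{r\ge2}\frac{\kappa_r\,t^r}{r!\,(z^r-1)}\Bigr).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) Modulo constants we have $1-u=-e_1$ and $S=(\Omega-1)^{-1}$. The number
$(Df)(0)=f'(0)$ is the first coordinate of $f$. The truncation has no effect, because the
degrees in \eqref{wn} do not exceed $n$. So the term $k=0$ of \eqref{wn} is the coefficient
of $h^n$ in $-b^\top v$, and the terms with a given $k\ge1$ add up to the coefficient of $h^n$
in $-b^\top(SX)^{k-1}Sb$. Finally, $\sum_{k\ge1}(SX)^{k-1}S=T^{-1}$.

(b) The vector $b$ has symbol $M(t)-1$, and the series for $T^{-1}$ shows that $x$ has a
symbol, say $A(t)-1$. The equation $Tx=b$ becomes $A(zt)=M(t)A(t)$. Taking logarithms gives
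\eqref{A}.
\end{proof}

\section{The coefficients near a rational energy}
\label{sec.rat}

The aim of this section is Proposition \ref{prop.laurent}, a lower bound for the polar part
of $f_n^\pm$ at $p/q$. We proceed as follows.
\begin{itemize}
\item[(a)] Find a multiple $Q$ of $q$ for which $\kappa_Q$ is not too small.
\item[(b)] Show that for small $h\ne0$ the resonance at $p/q$ splits into simple poles of
$T^{-1}$. By symmetry, the residues of $w^{(N)}$ control those of the whole vector $x$.
\item[(c)] Bound the residues of $x$ from below by $\kappa_Q$, using \eqref{A}.
\item[(d)] Recover the Laurent coefficients of $f_n^\pm$ from a contour integral around the
poles.
\end{itemize}

\subsection{The cumulants of the potential}

Given an integer $j_0\ge1$, we call $q$ {\em admissible} if it has a multiple
$Q\le j_0q$ with $|\kappa_Q|\ge Q^{-Q}$. We use two classical results.
\begin{itemize}
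\item {\em Fabry's gap theorem} \cite[Ch.~5]{Mo}. If the indices of the non-zero
coefficients of a power series have density zero, and its radius of convergence is positive
and finite, then every point of the circle of convergence is singular.
\item {\em The theorem of Marcinkiewicz and Ostrovskii} \cite[Ch.~II]{LO}. If $M$ is entire
and has no zeros, and $\log\log\max_{|t|\le R}|M(t)|=o(R)$ as $R\to\infty$, then $V$ is
Gaussian.
\end{itemize}
If $\BE e^{|V|^a}<\infty$ with $a>1$, then $M$ is entire of finite order. So the second
result proves the last two sentences of Theorem \ref{thm.dim}.

\begin{lemma}
\label{lem.cum}
\begin{itemize}
\item[(a)] If $M$ has a zero in its open disc of convergence, then there is $j_0$ for which
all large $q$ are admissible.
\item[(b)] If $V$ is not Gaussian, then the set $\CQ$ of admissible integers for $j_0=1$ has
positive upper density.
\end{itemize}
\end{lemma}

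\begin{proof}
(a) Let $t_1,\dots,t_k$ be the zeros of $M$ of least modulus $R$, repeated with multiplicity.
Subtracting the corresponding poles from $M'/M$, we find $R_1>R$ with
\[
\frac{\kappa_r}{(r-1)!}=-\sum_{l=1}^kt_l^{-r}+O(R_1^{-r}).
\]
By the pigeonhole principle, each $q$ has a multiple $Q\le6^kq$ such that
$|\arg t_l^Q|\le\pi/3$ for all $l$. For large $q$ it follows that
$|\kappa_Q|\ge\frac13(Q-1)!\,R^{-Q}\ge Q^{-Q}$.

(b) Suppose that $\CQ$ has density zero. Write $\kappa=\kappa^{(0)}+\kappa^{(1)}$, where
$\kappa^{(1)}$ collects the terms with index in $\CQ$. Then $\kappa^{(0)}$ is entire, and
$|\kappa^{(0)}(t)|\le\sum_r|t|^r/r!^2\le e^{2\sqrt{|t|}}$.

If $\kappa$ had a finite radius of convergence $R$, then the series of $M=e^\kappa$ would
converge for $|t|<R$. So $\BE e^{tV}$ would be holomorphic in the strip $|\re t|<R$. Then
$\kappa$, and with it $\kappa^{(1)}$, would continue across each point of $|t|=R$ in the strip
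at which $M\ne0$. This contradicts Fabry's theorem. Therefore $\kappa$ is entire.

Let $G=\{|t|<1\}\cup\{|t-i|<1/2\}$. Consider the Banach space of bounded holomorphic functions
$g=\sum g_rt^r$ on $G$ with $g_r=0$ for $r\notin\CQ$. By Fabry's theorem each such series has
radius of convergence greater than $1$. So the space is the union over $k\ge1$ of the closed,
convex, symmetric sets $\{g:|g_r|\le k(1+1/k)^{-r}\text{ for all }r\}$. By Baire's theorem one
of them contains a ball about $0$. Hence there are $\rho>1$ and $C$ such that
\begin{equation}
\label{baire}
\max_{|t|\le\rho}|g(t)|\le C\sup_G|g|
\end{equation}
for all $g$ in the space.

Put $m(R)=\max_{|t|\le R}|\kappa(t)|$. Since $|M(t)|\le M(\re t)$, we have
$\re\kappa(t)\le m(R)$ for $|t-iR|\le R$. The Borel--Carath\'eodory inequality gives
$|\kappa(t)|\le5m(R)$ for $|t-iR|\le R/2$. Applying \eqref{baire} to $\kappa^{(1)}(Rt)$, we
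obtain
\[
m(\rho R)\le C\bigl(m(R)+e^{C\sqrt R}\bigr).
\]
Iteration gives $\log m(R)=O(\sqrt R)$. By the theorem of Marcinkiewicz and Ostrovskii $V$ is
Gaussian, which is a contradiction.
\end{proof}

\subsection{Splitting the resonance into simple poles}
\label{sub.poles}

In the rest of this section and in Section \ref{sec.irr}, $j_0$ is fixed, $L\ge j_0$ is an
integer, and $p/q$ is a reduced fraction with $q$ sufficiently large in terms of $L$. It is
essential to keep track of $L$. The constants $C,C_0,C_1,C_2$ depend only on the law of $V$ and
on $j_0$. The positive constants $C_L,c_L,\epsilon_L$ and those implied by $O_L$ may also
depend on $L$. None of them depends on $p$ or $q$. We often use that $C_L^{Lq}\le q^q$ for
large $q$.

Take $N=Lq+1$ in \eqref{model}, and put
\[
\zeta=e^{2\pi ip/q},\qquad z=\zeta e^y,\qquad \rho_1=\frac1{2Nq}.
\]
We call the indices $q,2q,\dots,Lq$ {\em resonant}. For $|y|\le\rho_1$ and $1\le j\le N$ we have
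\begin{equation}
\label{divisors}
|z^j-1|\ge3/q\quad\text{if $j$ is not resonant},\qquad
|z^j-1|\ge q|y|/2\quad\text{for all }j.
\end{equation}
For $|h|\le q^{-3/2}$ we have $\|X\|=O_L(q^2|h|^2)$, $\|b\|=O_L(q|h|^2)$ and
$b^\top v=O_L(|h|^2)$. By the Neumann series there is $\epsilon_L\in(0,1)$ such that $T$ is
invertible, with
\begin{equation}
\label{neumann}
\|x\|\le1\ \text{ and }\ |w^{(N)}|\le1,\qquad\text{whenever }\
0<|y|\le\rho_1\ \text{ and }\ |h|^2\le\epsilon_L|y|/q .
\end{equation}
We may assume that $\epsilon_L^{-1}\ge6\sigma^2(L+1)$. Put
\[
\rho_0=\epsilon_L^{-1}q^{-3}.
\]
Then $\rho_0\le\rho_1$, and \eqref{neumann} applies for $|y|=\rho_0$ and $|h|\le q^{-2}$.

\begin{lemma}
\label{lem.poles}
Let $|h|=q^{-2}$. As a function of $y$ in the disc $|y|\le\rho_0$, the matrix $T^{-1}$ has
exactly $L$ poles
\[
y_l=3\sigma^2qh^2\,Y_l,\qquad|Y_l-l|<\tfrac14,\qquad l=1,\dots,L.
\]
They are simple and satisfy $|y_l|\le\rho_0/2$. The residue at $y_l$ has the form
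$\xi_l\xi_l^\top$, with $\xi_l\in\BC^N$ and $\|\xi_l\|\le1$.
\end{lemma}

\begin{proof}
We have $X=\frac12\sigma^2h^2J^2+O_L(q^{-3})$ and $\|X\|=O_L(q^{-2})$. Write matrices in block
form, with the label $0$ for the resonant indices and $1$ for the others. By \eqref{divisors},
$T_{11}$ is invertible and $\|T_{11}^{-1}\|\le q$. So
$\det T=\det T_{11}\det\Sigma$, where
\[
\Sigma=T_{00}-X_{01}T_{11}^{-1}X_{10}=T_{00}+O_L(q^{-3}).
\]
The matrix $J^2$ has five non-zero diagonals, and $(J^2)_{jj}=6j^2$ for $j<N$. Also
$z^{lq}-1=lqy+O_L(q^{-4})$. In the variable $Y$ defined by $y=3\sigma^2qh^2Y$, we get
\[
\Sigma=3\sigma^2q^2h^2\Bigl(\diag\bigl(l(Y-l)\bigr)_{l=1}^L+O_L(q^{-1})\Bigr).
\]
This holds uniformly in the disc $|Y|\le(3\sigma^2\epsilon_L)^{-1}$, whose radius is at least
$2(L+1)$. By Rouch\'e's theorem $\det T$ has one simple zero in each disc $|Y-l|<1/4$, and no
other zeros.

At a simple zero of $\det T$, the pole of $T^{-1}$ is simple and its residue has rank one. The
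residue is symmetric, so it equals $\xi_l\xi_l^\top$ for some vector $\xi_l$. On the circle
$|Y-l|=1/4$, block inversion gives $\|T^{-1}\|=O_L(q^2)$. This circle has length $O_L(q^{-3})$
in the $y$-plane. Hence $\|\xi_l\|^2=\|\xi_l\xi_l^\top\|=O_L(q^{-1})$.
\end{proof}

\subsection{A lower bound for the residues}

Put $\beta_l=\xi_l^\top b$. Since $b$ and $v$ do not depend on $y$, we have
\begin{equation}
\label{residues}
\operatorname*{Res}_{y=y_l}x=\beta_l\,\xi_l,\qquad
\operatorname*{Res}_{y=y_l}w^{(N)}=-\beta_l^2 .
\end{equation}
Let $\eta$ be the supremum of $|\beta_l|$ over $1\le l\le L$ and $|h|=q^{-2}$.

\begin{lemma}
\label{lem.res}
If $q$ is admissible, then $\eta\ge q^{-Cq}$.
\end{lemma}

\begin{proof}
For $j\le N$, regard the coefficient $A_j$ of \eqref{A} as a function of $y$. Its only possible
pole in $|y|\le\rho_0$ is $y=0$. By Lemma \ref{lem.model}(b), $\omega_jA_j$ is the coefficient
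of $h^j$ in $x_j$, and $\omega_j\ge1$. So \eqref{neumann} and Cauchy's estimate in $h$ give
\begin{equation}
\label{Abound}
|A_j|\le q^{2j}\qquad\text{for }|y|=\rho_0 .
\end{equation}
For $m\ge0$, the vector $\frac1{2\pi i}\oint_{|y|=\rho_0}y^mx\,dy$ is holomorphic in
$|h|\le q^{-2}$. On the circle $|h|=q^{-2}$ it equals $\sum_ly_l^m\beta_l\xi_l$, so its norm is
at most $L\eta(\rho_0/2)^m$. By Cauchy's estimate again, the coefficient of $y^{-m-1}$ in $A_j$
has modulus at most $L\eta(\rho_0/2)^mq^{2j}$. Summing over $m$, we see that the polar part of
$A_j$ is bounded on $|y|=\rho_0$ by
\begin{equation}
\label{Apolar}
\eta'q^{2j},\qquad\text{where }\ \eta'=2L\eta/\rho_0 .
\end{equation}
If $\eta'>1$ the lemma holds, so assume that $\eta'\le1$. Then the regular part of $A_j$ is
bounded on this circle by $2q^{2j}$.

Let $Q\le j_0q\le N$ be a multiple of $q$ with $|\kappa_Q|\ge Q^{-Q}$. The logarithm of
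\eqref{A} gives
\[
\frac{\kappa_Q}{Q!\,(e^{Qy}-1)}=\sum_{k\ge1}\frac{(-1)^{k-1}}k
\sum_{\substack{j_1+\dots+j_k=Q\\ j_1,\dots,j_k\ge1}}A_{j_1}\cdots A_{j_k}.
\]
The right side has at most $2^Q$ terms. Replace each $A_j$ in it by its regular part. The result
is holomorphic in $|y|\le\rho_0$. By \eqref{Abound} and \eqref{Apolar}, it differs from the
original sum by at most $4^Q\eta'q^{2Q}$ on $|y|=\rho_0$. Integrating over this circle, we obtain
\[
\frac{|\kappa_Q|}{Q\cdot Q!}\le\rho_0\,4^Q\eta'q^{2Q}=2L\,4^Qq^{2Q}\,\eta .
\]
Since $Q\le j_0q$ and $L\le q$, the lemma follows.
\end{proof}

\subsection{An integral formula for the Laurent coefficients}

From now on we fix a sign in \eqref{fn} and write $f_n=f_n^\pm$. The local variable at
$\alpha=p/q$ is $y=2\pi i(\alpha-p/q)$.

\begin{proposition}
\label{prop.laurent}
There is a constant $C_1\ge\max(2,j_0)$ with the following property. Let $L\ge C_1$, and let $q$
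be admissible and large in terms of $L$. Then for each reduced fraction $p/q$ there are integers
$n$ and $m\ge0$ with
\begin{equation}
\label{nm}
Lq/2\le n\le Lq,\qquad n-C_1q\le2m\le n,
\end{equation}
such that the coefficient of $y^{-m-1}$ in the Laurent series of $f_n$ at $p/q$ has modulus at
least $q^{m-C_1q}$.
\end{proposition}

\begin{proof}
Put $f(h,y)=w^{(N)}(h,\zeta e^y)\pm w^{(N)}(-h,\zeta^{-1}e^{-y})$. For $m\ge0$ and
$|h|\le q^{-2}$ consider
\begin{equation}
\label{Im}
I_m(h)=\frac1{2\pi i}\oint_{|y|=\rho_0}y^mf(h,y)\,dy=\sum_{n\ge2}I_{m,n}h^n .
\end{equation}
By Lemma \ref{lem.model}(a), for $n\le N$ the number $I_{m,n}$ is the coefficient of $y^{-m-1}$
in $f_n$. We estimate \eqref{Im} in two ways.

{\em Enlarging the contour.} By the series for $T^{-1}$, the coefficient of $h^n$ in $f$ is
holomorphic in $0<|y|\le\rho_1$, with a pole of order at most $n/2$ at $y=0$. So $I_{m,n}=0$ for
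$n<2m$. We may also compute $I_{m,n}$ on the circle $|y|=\rho_1\le q^{-2}$, where \eqref{neumann}
holds for $|h|\le c_Lq^{-3/2}$. This gives
\begin{equation}
\label{Imn}
|I_{m,n}|\le C_L^n\,q^{3n/2-2m}.
\end{equation}

{\em Collapsing the contour.} Choose $h$ with $|h|=q^{-2}$ and $\max_l|\beta_l|\ge\eta/2$. Lemma
\ref{lem.poles} applies to both terms of $f$. The poles of the second term lie at
$3\sigma^2qh^2Y_l$ with $|Y_l-l|<1/4$ and $l=-1,\dots,-L$, so they are distinct from those of the
first. By the residue theorem,
\[
I_m(h)=(3\sigma^2qh^2)^m\sum_{0<|l|\le L}R_lY_l^m ,
\]
where the $R_l$ do not depend on $m$, and $R_l=-\beta_l^2$ for $l>0$ by \eqref{residues}. The $2L$
points $Y_l$ are at mutual distance at least $1/2$, and $3/4\le|Y_l|\le L+1$. So the inverse of
their Vandermonde matrix has norm $O_L(1)$. Put $m_0=\lceil Lq/4\rceil$. Then there is
$m\in[m_0,m_0+2L)$ with
\[
\Bigl|\sum_lR_lY_l^m\Bigr|\ge c_L\max_l|R_lY_l^{m_0}|\ge\tfrac14c_L(3/4)^{m_0}\eta^2 .
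\]
For this $m$, Lemma \ref{lem.res} gives
\begin{equation}
\label{Ilower}
|I_m(h)|\ge q^{-3m-C_0q},
\end{equation}
where $C_0$ does not depend on $L$.

{\em Comparison.} Write $n=2m+k$ with $k\ge0$. By \eqref{Imn},
\[
|I_{m,n}h^n|\le C_L^{2m}q^{-3m}(C_Lq^{-1/2})^k\le q^{q-3m-k/3}.
\]
So the terms of \eqref{Im} with $k>3(C_0+2)q$ add up to less than half of the right side of
\eqref{Ilower}. Hence there is $k\le3(C_0+2)q$ with
$|I_{m,n}|q^{-2n}\ge q^{-3m-(C_0+1)q}$. As $n\ge2m$, this gives $|I_{m,n}|\ge q^{m-(C_0+1)q}$.
Finally,
\[
Lq/2\le n\le Lq/2+4L+2+3(C_0+2)q ,
\]
and the right side is at most $Lq$ if $L\ge6(C_0+3)$ and $q$ is large. We can take
$C_1=\max(j_0,6(C_0+3))$.
\end{proof}

\section{The coefficients at irrational energies}
\label{sec.irr}

On the scale $|\alpha-p/q|\approx q^{-2}$, the lower bound of Proposition \ref{prop.laurent} matches
the upper bound \eqref{wbound} up to a factor $q^{Cq}$. When $L$ is large, this factor is small on
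the scale of $q^n$. We deduce that $f_n$ is close to its upper bound outside a very thin set.

\subsection{The set where a coefficient is small}

We use {\em Cartan's lemma} in the following form \cite{Ca,Lu}. Let $\theta>0$ and $a>0$. The set
where a monic polynomial of degree $k\ge1$ has modulus at most $a^k$ can be covered by at most $k$
discs, whose diameters $d_j$ satisfy $\sum_jd_j^\theta\le e\,(4a)^\theta$.

\begin{lemma}
\label{lem.cartan}
Let $g$ be holomorphic in the unit disc, with $|g|\le1$. Let $0<t\le1/4$, $B>0$, $K'>3$ and
$\theta>0$, and suppose that $\max_{|s|\le t^2}|g(s)|\ge e^{-B}$. Then the set
$\{|s|\le t^2:|g(s)|\le e^{-K'B}\}$ can be covered by finitely many discs, whose diameters satisfy
\[
\sum_jd_j^\theta\le e\,\bigl(8\,t^{(K'-3)/2}\bigr)^\theta .
\]
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_k$ be the zeros of $g$ in $|s|\le t$, with multiplicity. Write $g=g_0g_1$, where
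$g_0=\prod_j(s-s_j)/(1-\bar s_js)$. Then $|g_0|\le1$ and $|g_1|\le1$. Choose $s_*$ with
$|s_*|\le t^2$ and $|g(s_*)|\ge e^{-B}$. At $s_*$ each factor of $g_0$ has modulus at most
$2t\le t^{1/2}$, so $e^{-B}\le t^{k/2}$.

The function $-\log|g_1|$ is non-negative and harmonic in $|s|<t$, and it is at most $B$ at $s_*$.
By Harnack's inequality it is at most $(5/3)^2B<3B$ on $|s|\le t^2$. So on the set in question
$|g_0|\le e^{-(K'-3)B}$. If $k=0$, the set is therefore empty. Otherwise we have
$\prod_j|s-s_j|\le(2t^{(K'-3)/2})^k$ on it, and Cartan's lemma applies.
\end{proof}

\begin{proposition}
\label{prop.thin}
Let $0<\epsilon<1/4$, $0<\theta\le1$ and $K\ge1$. There are $L$ and $q_0$ with the following
property. For each reduced fraction $p/q$ with $q\ge q_0$ admissible, there is $n\in[q,Lq]$ such that
for all $0<r\le2$ the set
\[
\CB(p/q,r)=\Bigl\{\alpha\text{ irrational}:\ \Bigl|\alpha-\frac pq\Bigr|\le\frac r{q^2},\quad
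|f_n(\alpha)|\le\Bigl(\frac{q^3}r\Bigr)^{(\frac12-\epsilon)n}\Bigr\}
\]
can be covered by finitely many intervals $I_j$ with
\begin{equation}
\label{cover}
\sum_j|I_j|^\theta\le\bigl(q^{-2}(r/4)^K\bigr)^\theta .
\end{equation}
\end{proposition}

\begin{proof}
Let $L\ge C_1$, to be chosen at the end, and take $n$ and $m$ from Proposition \ref{prop.laurent}.
Put $d=\lfloor n/2\rfloor$ and use the variable $s=q^2(\alpha-p/q)$. In this variable the fractions
with denominator at most $n$ are at mutual distance at least $L^{-2}$. Let $\Pi(s)$ be the monic
polynomial with a simple zero at each of these fractions that lies in $|s|\le33$. Then $\Pi(0)=0$ and
$\deg\Pi\le67L^2$.

{\em An upper bound.} We claim that
\begin{equation}
\label{deltaPi}
\delta_n(e^{\pm2\pi i\alpha})\ge c_L|\Pi(s)|/q\qquad\text{for complex }|s|\le32 .
\end{equation}
Let $1\le j\le n$, let $k$ be an integer nearest to $j\alpha$, and put $s'=q^2(k/j-p/q)$. Since
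$|\im j\alpha|\le1$, the number $|e^{\pm2\pi ij\alpha}-1|$ is at least an absolute constant times
$|j\alpha-k|$. If $s'=0$ then $j\ge q$, and otherwise $|s'|\ge q/j$. In both cases
\[
|j\alpha-k|=\frac{j\,|s-s'|}{q^2}\ge\frac{|s-s'|}{q\max(1,|s'|)} .
\]
If $|s'|>33$, this is at least $1/(33q)$, while $|\Pi(s)|\le C_L$. If $|s'|\le33$, then $s'$ is a zero
of $\Pi$ and $|\Pi(s)|\le C_L|s-s'|$. This proves \eqref{deltaPi}. By \eqref{wbound} we now have
$|\Pi^df_n|\le C_L^nq^{3n/2}$. So the function
\[
g(s)=q^{-3n/2-q}\,\Pi(s)^df_n(p/q+s/q^2)
\]
is holomorphic in $|s|<32$, and $|g|\le1$ there.

{\em A lower bound.} Put $r'=r/(4L^2)$. The only pole of $f_n$ in $|s|\le r'$ is $s=0$, and
$|\Pi|\ge c_Lr'$ on $|s|=r'$. Since $y=2\pi is/q^2$, Proposition \ref{prop.laurent} and Cauchy's
estimate give
\[
\max_{|s|=r'}|g|\ge q^{-3n/2-q}\,(c_Lr')^d\,q^{m-C_1q}\Bigl(\frac{q^2}{2\pi r'}\Bigr)^{m+1}
\ge q^{3(m-n/2)-(C_1+2)q}\,(r')^{d-m-1}.
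\]
By \eqref{nm}, both $n/2-m$ and $d-m-1$ are at most $C_1q$. Also $r/q\le r'\le1$ and
$r/q\le q^{-1/2}$. Therefore
\begin{equation}
\label{glower}
\max_{|s|\le r}|g|\ge(r/q)^{C_2q},
\end{equation}
where $C_2$ does not depend on $L$ or $r$.

{\em Conclusion.} On $\CB(p/q,r)$ we have $|\Pi|\le C_Lr$. As $r^d\le r^{n/2}(q/r)^{1/2}$ and
$n\ge Lq/2$, it follows that on this set
\[
|g|\le(q/r)^{1/2}(r/q^3)^{\epsilon n}\le(r/q)^{\epsilon Lq/4}.
\]
In view of \eqref{glower}, we can apply Lemma \ref{lem.cartan} to $g(32s)$, with
\[
t^2=r/32,\qquad B=C_2q\log(q/r),\qquad K'=\epsilon L/(4C_2).
\]
We obtain a cover of $\CB(p/q,r)$ by intervals with
\[
\sum_j|I_j|^\theta\le e\,\bigl(256\,q^{-2}(r/32)^{(K'-3)/4}\bigr)^\theta .
\]
This implies \eqref{cover} once $L$ is so large that $(K'-3)/4\ge K$ and
$8^{(K'-3)/4}\ge256\,e^{1/\theta}$.
\end{proof}

For $0<\epsilon<1/4$ and $n_0\ge2$, let $\CX=\CX(\epsilon,n_0)$ be the set of irrational
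$\alpha\in(0,1)$ such that
\[
|f_n(\alpha)|\le n^{(3/2-4\epsilon)n}\qquad\text{for all }n\ge n_0 .
\]
The irrationals with $\ord(f_n(\alpha))<3/2$ are covered by countably many of these sets. For large
$q$ we have $(Lq)^{3/2-4\epsilon}\le(q^3/2)^{1/2-\epsilon}$. So after increasing $q_0$ in Proposition
\ref{prop.thin}, we may assume that
\begin{equation}
\label{XB}
\CX\cap\{|\alpha-p/q|\le r/q^2\}\subset\CB(p/q,r),\qquad0<r\le2 .
\end{equation}

\subsection{The order at almost every energy}

\begin{proof}[Proof of Theorem \ref{thm.ae}]
By \eqref{upper} it suffices to show that each set $\CX$ has measure zero. Take $j_0=1$, and apply
Proposition \ref{prop.thin} and \eqref{XB} with $\theta=K=r=1$. For all large $q\in\CQ$, the interval
$I_{p/q}=\{|\alpha-p/q|\le q^{-2}\}$ then satisfies
\begin{equation}
\label{gap}
|I_{p/q}\setminus\CX|\ge q^{-2}.
\end{equation}
Let $\varphi$ be Euler's function. By Lemma \ref{lem.cum}(b) and the classical bound
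$\sum_{q\le P}q/\varphi(q)=O(P)$, there are $c>0$ and arbitrarily large $P$ such that at least $cP$
integers $q\in\CQ\cap(P/2,P]$ satisfy $\varphi(q)\ge cP$.

Let $I\subset(0,1)$ be an interval. By M\"obius inversion it contains $\varphi(q)|I|+O(\sqrt q)$
reduced fractions with denominator $q$. So for large $P$ as above, $I$ contains at least
$\frac12c^2P^2|I|$ intervals $I_{p/q}$ with $q\in\CQ\cap(P/2,P]$. These have length at most $8P^{-2}$,
and their centers are at mutual distance at least $P^{-2}$. Hence no point lies in more than $9$ of
them, and \eqref{gap} gives
\[
|I\setminus\CX|\ge\tfrac1{18}c^2|I| .
\]
As $c$ does not depend on $I$, the set $\CX$ has no Lebesgue density point.
\end{proof}

\subsection{The order outside a set of dimension zero}

\begin{proof}[Proof of Theorem \ref{thm.dim}]
By Lemma \ref{lem.cum}(a), we can choose $j_0$ so that all large $q$ are admissible. The rationals and
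the numbers with $\mu(\alpha)=\infty$ form a set of dimension zero. By \eqref{upper}, it remains to
treat the $\alpha$ with $\mu(\alpha)<\infty$ and
\begin{equation}
\label{bad}
\ord(f_n(\alpha))<\frac{1+\mu(\alpha)}2 .
\end{equation}

{\em The case $\mu(\alpha)=2$.} We show that each set $\CX$ has dimension zero. Fix $0<\theta\le1$, and
apply Proposition \ref{prop.thin} and \eqref{XB} with $K=2+1/\theta$. Let $I_*\subset(0,1)$ be a compact
interval that contains no fraction with denominator less than $q_0$. Countably many such intervals cover
$\CX$.

Let $I$ be an interval of length $\ell>0$ that contains a point $\alpha_0$ of $\CX\cap I_*$. By
Dirichlet's theorem there is a reduced fraction $p/q$ with
\[
a:=q\sqrt\ell\le1,\qquad|\alpha_0-p/q|\le\sqrt\ell/q=a/q^2 .
\]
If $\ell$ is small enough in terms of $I_*$, then $q\ge q_0$. Since $\ell=a^2/q^2$, the interval $I$ lies
within distance $2a/q^2$ of $p/q$. So $\CX\cap I\subset\CB(p/q,2a)$, and this set is covered by intervals
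with
\[
\sum_j|I_j|^\theta\le q^{-2\theta}(a/2)^{2\theta+1}\le\tfrac12\ell^\theta .
\]
The $I_j$ are shorter than $I$, so we can repeat the argument on those that meet $\CX\cap I_*$. Start from
a finite cover of $I_*$ by short intervals. Each repetition at least halves the sum of the $\theta$-th
powers of the lengths. Hence $\CX\cap I_*$ has $\theta$-dimensional Hausdorff measure zero, and so does
$\CX$.

{\em The case $2<\mu(\alpha)<\infty$.} If \eqref{bad} holds, then for some rational $\epsilon\in(0,1/4)$
the number $\alpha$ belongs to the set $\mathcal Y_\epsilon$ defined by
\[
2+\epsilon<\mu(\alpha)<\infty,\qquad\ord(f_n(\alpha))<(\tfrac12-\epsilon)(1+\mu(\alpha)).
\]
Fix $\epsilon$ and $0<\theta\le1$, and apply Proposition \ref{prop.thin} with $K=3/(\epsilon\theta)$. Let
$\alpha\in\mathcal Y_\epsilon$. There is an infinite sequence of reduced fractions with
$|\alpha-p/q|=q^{-\mu(\alpha)+o(1)}$. For each of them, let $r$ be the integer power of $2$ with
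$r/2<q^2|\alpha-p/q|\le r$. Then $q^3/r=q^{1+\mu(\alpha)+o(1)}$, and $n=q^{1+o(1)}$ because
$q\le n\le Lq$. So for all large $q$ in the sequence we have $r\le q^{-\epsilon}$ and
$\alpha\in\CB(p/q,r)$.

Thus every point of $\mathcal Y_\epsilon$ lies in sets $\CB(p/q,r)$ with arbitrarily large $q$, where
$0<p<q$ and $r\le q^{-\epsilon}$ is a power of $2$. By \eqref{cover}, the sum of $|I_j|^\theta$ over the
covers of all these sets is at most
\[
\sum_{q\ge q_0}q\sum_{r\le q^{-\epsilon}}r^{3/\epsilon}\le2\sum_{q\ge q_0}q^{-2}<\infty .
\]
Therefore $\mathcal Y_\epsilon$ has $\theta$-dimensional Hausdorff measure zero. In both cases $\theta$ was
arbitrary, and the theorem follows.
\end{proof}

\section{The Gaussian potential}
\label{sec.gauss}

In this section we prove Theorem \ref{thm.gauss}. Let $M(t)=e^{\sigma^2t^2/2}$ and let $\alpha$ be
irrational. The objects in \eqref{model} depend on $h$ only through the variable $\tau$ defined by
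$\sigma^2h^2/2=i\tau$, and they are holomorphic near $\tau=0$. The point is that both $\Omega$ and
$M(hJ)=e^{i\tau J^2}$ are unitary when $\tau$ is real.

\subsection{A Gram formula for the coefficients}

Put
\[
F(\tau)=i\,w^{(N)}=\sum_{k\ge1}F_k\tau^k .
\]
By Lemma \ref{lem.model}(a), $F_k$ does not depend on $N$ once $N\ge2k$. The equation $Tx=b$ and the
definition of $w^{(N)}$ can be written as
\begin{equation}
\label{unitary}
e^{i\tau J^2}(v+x)=v+\Omega x,\qquad w^{(N)}=-v^\top(\Omega-1)x .
\end{equation}
Define an element $\Psi(\tau)=\sum_{k\ge0}\Psi_k\tau^k$ of the Hilbert space $L^2([0,1];\BC^N)$ by
\[
\Psi(\tau)(s)=e^{is\tau J^2}J(v+x)=e^{is\tau J^2}(e_1+Jx),\qquad0\le s\le1 .
\]
Our Hermitian products are antilinear in the first variable, and a prime denotes evaluation at a second
point $\tau'$. Differentiate $\langle e^{is\tau'J^2}(v+x'),e^{is\tau J^2}(v+x)\rangle$ in $s$ and
integrate over $[0,1]$. Since $J$ is real symmetric, $\Omega$ is unitary and $v$ is real, \eqref{unitary}
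gives
\begin{align*}
i(\tau-\overline{\tau'})\langle\Psi(\tau'),\Psi(\tau)\rangle
&=\langle v+\Omega x',v+\Omega x\rangle-\langle v+x',v+x\rangle\\
&=v^\top(\Omega-1)x+\overline{v^\top(\Omega-1)x'}
=i\bigl(F(\tau)-\overline{F(\tau')}\bigr).
\end{align*}
Taking $\tau=\overline{\tau'}$ shows that the $F_k$ are real. Dividing by $\tau-\overline{\tau'}$ and
comparing coefficients, we get
\begin{equation}
\label{gram}
F_{j+k+1}=\langle\Psi_j,\Psi_k\rangle,\qquad j,k\ge0 .
\end{equation}
As $N$ is arbitrary, the Hankel matrices $(F_{j+k+1})$ of all sizes are positive semidefinite. By
Hamburger's theorem, $(F_{k+1})_{k\ge0}$ is the moment sequence of a positive measure on the real line. So
$a_m=F_{2m+1}$ is the moment sequence of a positive measure on $[0,\infty)$.

For real $\lambda$, \eqref{zh} gives $\tau=i\Lambda$. So \eqref{remainder} says that
$W\sim-i\sum_kF_k(i\Lambda)^k$. The real part of this series is $\sum_m(-1)^ma_m\Lambda^{2m+1}$, as the
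theorem claims.

\subsection{A lower bound for the coefficients}

Take $N\ge4m+2$. By \eqref{gram} we have $a_m=\|\Psi_m\|^2$, so any one coordinate of $\Psi_m$ gives a lower
bound. By Lemma \ref{lem.model}(b), the vector $h\Psi(\tau)(s)$ has symbol
\[
t\,e^{s\sigma^2t^2/2}A(t)=t\exp\Bigl(\frac{\sigma^2t^2}2\Bigl(s+\frac1{z^2-1}\Bigr)\Bigr).
\]
Therefore the coordinate of $\Psi_m(s)$ with index $2m+1$ equals
\[
\omega_{2m+1}\frac{i^m}{m!}\Bigl(s+\frac1{z^2-1}\Bigr)^m .
\]
Since $|z|=1$, the real part of $1/(z^2-1)$ is $-1/2$. It follows that
\[
a_m\ge\frac{(2m+1)!\,(2m)!}{m!^2}\int_0^1\Bigl(s-\frac12\Bigr)^{2m}ds
=\Bigl(\frac{(2m)!}{2^m\,m!}\Bigr)^2 .
\]
The coefficient $a_m$ belongs to $\lambda^{4m+2}$, so $\ord(\gamma_n(\alpha))\ge1/2$. This completes the
proof of Theorem \ref{thm.gauss}.\qed

\medskip

Two questions are not answered by our arguments.

\begin{problem}
For the Gaussian potential we have only shown that
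$1/2\le\ord(\gamma_n(\alpha))\le(1+\mu(\alpha))/2$, and we have given no lower bound for $\CN_n$. Are both
orders equal to $3/2$ almost everywhere?
\end{problem}

\begin{problem}
Can the exceptional set of Theorem \ref{thm.dim} contain an irrational energy at which one of the series
\eqref{series} converges?
\end{problem}

\end{document}
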